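\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Aff}{{\mathbf A}}
\newcommand{\Sch}{{\mathbf S}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\jet}{\operatorname{jet}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

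\begin{document}

\title{Bertini theorems for positivity over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G15; Secondary 11G50, 14J70, 14M10}

\begin{abstract}
Let $X$ be a closed subscheme of $\PP^n$ of dimension $m$ over $\F_q$.
We prove that the intersection of $X$ with $c\ge m/2$ random hypersurfaces
of degree $d$ has ample cotangent sheaf, except with probability
exponentially small in $d$. This is a finite field form of Debarre's
ampleness conjecture. With similar probability, every subvariety of a single
hypersurface section is of general type. Both results come from a height
inequality for the derivatives of a random polynomial. The inequality is
uniform in the characteristic, so it also gives unconditional Bertini theorems
over $\Z$ whose conclusions hold in all fibers at once.
\end{abstract}

\maketitle

\section{Introduction}
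\label{introduction}

Hypersurface sections of large degree tend to be more positive than the variety
from which they are cut. For example, Debarre~\cite{debarre} conjectured that
the intersection of at least $m/2$ general hypersurfaces of large degree in
$\PP^m$ has ample cotangent bundle. Xie~\cite{xie} proved this over every
infinite field, and Brotbek and Darondeau~\cite{bd} proved it with $\PP^m$
replaced by any smooth projective variety in characteristic~$0$.
(See \cite{deng,cr} for degree bounds.) These proofs treat equations of a
special shape and then use the openness of ampleness to obtain a dense open set
of good equations. Over a finite field, a dense open set may contain very few
of the rational points, or none.

Poonen~\cite{poonen} overcame the corresponding difficulty for smoothness, by
computing the density of smooth hypersurface sections as the degree tends to
infinity. He expressed the hope that other theorems could be freed of an
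infinite ground field in the same way; geometric irreducibility was later
treated in~\cite{cp}. Poonen's sieve imposes one condition at each closed point.
Ampleness imposes one condition on each \emph{curve}, and curves are far too
numerous to be treated one at a time. We show below that these conditions
nevertheless hold simultaneously with probability tending to~$1$.

Let $\F_q$ be a finite field, and let $k$ be an algebraic closure. For a ring
$R$, let $S_d(R)$ be the module of homogeneous polynomials of degree $d$ in
$R[x_0,\dots,x_n]$. Fix $c\ge1$. If $X$ is a subscheme of $\PP^n$ and
$f=(f_1,\dots,f_c)\in S_d(R)^c$, let $X_f$ be the subscheme of $X_R$ defined by
$f_1=\dots=f_c=0$. A coherent sheaf $\mathcal F$ on a projective scheme is
\emph{ample} if $\OO(1)$ is ample on $\PP(\mathcal F):=\Proj\Sym\mathcal F$.

\begin{theorem}[Ample cotangent sheaves]
\label{cotangent}
Let $X$ be a closed subscheme of $\PP^n$ of dimension $m$ over $\F_q$, and let
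$c\ge m/2$. There exist $\epsilon,\eta>0$ such that for $d\gg1$, all but a
fraction at most $q^{-\eta d}$ of the $f\in S_d(\F_q)^c$ have the following
property: $\Omega^1_{X_f}(-i)$ is ample for all integers $0\le i\le\epsilon d$.
\end{theorem}

\begin{theorem}[Subvarieties of general type]
\label{generaltype}
Let $X$ be a closed subscheme of $\PP^n$ over $\F_q$. There exist
$\epsilon,\eta>0$ such that for $d\gg1$, all but a fraction at most
$q^{-\eta d}$ of the $f\in S_d(\F_q)$ have the following property: if $W$ is a
smooth integral $k$-variety of positive dimension and $\phi\colon W\to(X_f)_k$
is generically unramified, then some positive power of
$\omega_W\otimes\phi^*\OO(-\lceil\epsilon d\rceil)$ has a nonzero section.
\end{theorem}

\begin{rems}\hfill
\begin{enumerate}
\item If $X$ is smooth, then $X_f$ is smooth with positive
probability~\cite{poonen,bk}. Thus almost all \emph{smooth} complete
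intersections of codimension $c\ge m/2$ have ample cotangent bundle. See
Corollary~\ref{smooth}.
\item The bound $c\ge m/2$ is optimal for $X=\PP^m$; see
Section~\ref{cotangentsection}. So is the shape of the error term, since a given
line lies in $X_f$ with probability $q^{-c(d+1)}$.
\item In Theorem~\ref{generaltype}, $W$ need not be proper. It follows that
every positive-dimensional subvariety $V$ of $(X_f)_k$ is of \emph{general
type}, in the sense that every normal projective birational model of $V$ has big
canonical divisor. (Remove from the model its singular locus and the
indeterminacy locus of its map to $V$.) In particular, $(X_f)_k$ contains no
rational curves and no nonzero abelian varieties. For very general complex
hypersurfaces, results of this kind are due to Clemens~\cite{clemens} and
Ein~\cite{ein}.
\end{enumerate}
\end{rems}

Both theorems will be deduced from a statement about arbitrary algebraic
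conditions on the derivatives of $f$. By a \emph{function field} we mean the
function field $K$ of a smooth projective integral curve $C$ over $k$. The
\emph{height} of a point $x$ of a projective space over $K$ is the degree $h(x)$
of $x^*\OO(1)$ on $C$. Let $\Aff^n=\{x_0\ne0\}\subset\PP^n$. By setting $x_0=1$,
identify $S_d(\F_q)$ with the space $A_{\le d}$ of polynomials of degree at most
$d$ in $\F_q[x_1,\dots,x_n]$.

Fix $r\ge0$. Let $D^\alpha$ be the Hasse derivatives, defined by
$t(x+\varepsilon)=\sum_\alpha(D^\alpha t)(x)\varepsilon^\alpha$. Write
\[
 \jet t=(D^\alpha t)_{|\alpha|\le r},\qquad
 \jet f=(\jet f_1,\dots,\jet f_c).
\]
These vectors have $J:=\binom{n+r}{r}$ and $N:=cJ$ entries, respectively.

\begin{theorem}[Height inequality]
\label{height}
Let $X$ be a closed subscheme of $\PP^n_\Z$ whose fibers over $\Spec\Z$ have
dimension at most $m$. Let $Z\subseteq\PP^b_\Z\times\Aff^N_\Z$ be defined by
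bihomogeneous polynomials. Assume that for every geometric point $y$ of
$\PP^b_\Z$, the cone $Z_y\subseteq\Aff^N$ is empty or has codimension at least
$m$. Then there exist $\epsilon,\eta,d_0>0$ such that for every prime power $q$
and every $d\ge d_0$, all but a fraction at most $q^{-\eta d}$ of the
$f\in S_d(\F_q)^c$ have the following property: for every function field $K$,
every $x\in(X\cap\Aff^n)(K)$, and every $y\in\PP^b(K)$,
\[
 \bigl(y,(\jet f)(x)\bigr)\in Z(K)
 \quad\Longrightarrow\quad h(y)\ge\epsilon d\,h(x).
\]
\end{theorem}

Informally: if the derivatives of a random $f$ satisfy $m$ independent equations
along a curve in $X$, then the coefficients of those equations must vary along
the curve at a rate comparable to that of $f$ itself. There is no exceptional
set of curves.

Here is the plan of the proof. We write
\begin{equation}
\label{perturbation}
 f=f^0+\sum_{|\beta|=M}t_\beta\,\ell^{e\beta},
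\end{equation}
where $\ell=(\ell_0,\dots,\ell_m)$ is a Noether normalization of $X$, the integer
$M$ is fixed, $e$ is roughly proportional to $d$, and the $t_\beta$ are random
polynomials whose degree is a small multiple of $d$. We fix $f^0$ and at first
treat the jets of the $t_\beta$ as independent variables $u$. The conditions in
Theorem~\ref{height} then define a projective scheme $Y$ of triples $(x,u,y)$.
It depends on $f^0$, about which we know nothing, but its divisor at $u=\infty$
does not. The main step is to pass from positivity on this divisor to a height
inequality on $Y$, with a constant independent of $f^0$. The inequality holds
unless $u$ lies in a closed set $\Sigma$ of large codimension and of degree
$d^{O(1)}$. A sieve then shows that for most $t_\beta$, only finitely many points
of $X$ have $u\in\Sigma$.

Several ingredients are borrowed. Equations of the form~\eqref{perturbation}
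with $f^0=0$, and their comparison with a universal family independent of $e$,
are the basis of~\cite{bd}. Adding a structured random term to a uniform $f^0$,
and lowering a dimension one step at a time, are devices from the proof of
\cite[Lemma~2.6]{poonen}. Habegger~\cite{habegger} used Siu's bigness criterion
to obtain height inequalities on open subsets, and we use an effective form of
the criterion for the same purpose. Wronskians enter the proof of
Theorem~\ref{generaltype} much as they do in~\cite{brotbek}.

Theorem~\ref{height} is proved in Section~\ref{sieve}, and
Theorems~\ref{cotangent} and~\ref{generaltype} are deduced in
Section~\ref{applications}. Section~\ref{arithmetic} contains their analogues
over $\Z$. Theorem~\ref{height} also implies Conjecture~5.2 of~\cite{poonen},
one of the two hypotheses of Poonen's theorem on regular hypersurface sections
over $\Z$. We do not remove the other hypothesis, the $abc$ conjecture.

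\section{The height inequality: a sieve over curves}
\label{sieve}

The \emph{degree} of a closed subset of an affine space, or of a product of
projective spaces in its Segre embedding, is the sum of the degrees of its
irreducible components. We use the following standard facts~\cite{heintz}. In an
ambient space of fixed dimension, a closed set defined by equations of degree at
most $\delta$, where $\delta\ge2$, has degree $\delta^{O(1)}$. Intersecting with
a hypersurface of degree $\delta$ multiplies the degree by at most $\delta$.
Passing to the closure of a projection does not increase the degree. A variety
of degree $\delta$ is cut out by equations of degree at most $\delta$.

Implied constants may depend on the data in Theorem~\ref{height}, but not on
$q$, $d$, or any polynomials chosen after $d$.

\subsection{Reductions}
\label{reductions}

Theorem~\ref{height} depends only on the closed set $X$, and if it holds for two
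closed sets then it holds for their union. By noetherian induction we may assume
that $X$ is integral and not contained in $\{x_0=0\}$, and it suffices to prove
the conclusion for $x\in U(K)$, where $U$ is some nonempty open subset of $X$.

Let $\kappa$ be the prime field of the function field of $X$. Decreasing $m$
preserves the hypothesis on $Z$, so we may assume that $m=\dim X_\kappa$. By
graded Noether normalization, there are forms
$\ell_0,\dots,\ell_m\in\Z[x_0,\dots,x_n]$ of a common degree $a\ge1$ with no
common zero on $X_\kappa$. None of them vanishes identically on $X$, and their
common zeros on $X$ lie in finitely many fibers, each a proper closed subset of
$X$. Let $\Delta=\ell_0\cdots\ell_m$, and let $U$ be the complement in $X$ of
those fibers and of $\{x_0\Delta=0\}$.

We need only consider $q$ such that $U_k\ne\emptyset$. For these $q$, the
$\ell_i$ have no common zero on $X_k$, so $\dim X_k\le m$. If $m=0$ then every
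$x\in U(K)$ has height $0$, so assume $m\ge1$. Put
\[
 M=m+b+mJ,\qquad \nu=N\binom{M+m}{m}.
\]
Note that $\nu>M$. A point $u\in\Aff^\nu$ is a family of vectors
$u_\beta\in\Aff^N$ indexed by the $\beta\in\Z_{\ge0}^{m+1}$ with $|\beta|=M$.
We also view it as the $N$-tuple of forms
$u(\psi)=\sum_\beta u_\beta\psi^\beta$ in variables $\psi_0,\dots,\psi_m$.

\subsection{Points at infinity}
\label{infinity}

The two lemmas of this subsection correspond to the ``model situation''
of~\cite{bd}, where the codimension estimate builds on work of
Benoist~\cite{benoist}.

\begin{lemma}
\label{codimension}
Over an algebraically closed field, let $Z_0\subseteq\Aff^N$ be a closed cone of
codimension at least $m$. Then the set of $u\in\Aff^\nu$ such that
$\{\psi\in\PP^m:u(\psi)\in Z_0\}$ is infinite has codimension at least $M+1$.
\end{lemma}

\begin{proof}
We may assume that $Z_0$ is nonempty. After a linear change of coordinates
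$z_1,\dots,z_N$, its projection to the last $N-m$ coordinates is finite. Hence
for $1\le i\le m$ there is a homogeneous polynomial
$Q_i(z_i;z_{m+1},\dots,z_N)$, monic in $z_i$, that vanishes on $Z_0$.

Let $u_1,\dots,u_N$ be the forms making up $u$, and let $V_i\subseteq\PP^m$ be
defined by $Q_1(u)=\dots=Q_i(u)=0$. If $V_m$ is infinite, there is a first $i$
such that $\dim V_i>m-i$. Then $Q_i(u)$ vanishes on a positive-dimensional
component $V$ of $V_{i-1}$.

Fix all the forms except $u_i$. This fixes $V_{i-1}$. For each $V$, the monic
equation leaves finitely many possibilities for the restriction of $u_i$ to $V$.
The restriction map on forms of degree $M$ has rank at least $M+1$, because it
is injective on forms in two coordinates whose ratio is nonconstant on $V$. So
$u_i$ lies in a finite union of affine subspaces of codimension at least $M+1$.
\end{proof}

Define a projective scheme over $\Z$ by
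\[
 \calU=\{(\psi,u,y)\in\PP^m\times\PP^{\nu-1}\times\PP^b:(y,u(\psi))\in Z\}.
\]
Let $\pi\colon\calU\to\PP^{\nu-1}\times\PP^b$ be the projection, and let $\calN$
be the closed set over which the fibers of $\pi$ have positive dimension.

\begin{lemma}[Positivity at infinity]
\label{model}
We have $\dim\calN_k\le b+\nu-M-2$. There is an integer $C_0\ge1$ such that the
line bundle $\OO(-1,C_0,C_0)$ on $\calU$ is generated by global sections outside
$\pi^{-1}(\calN)$.
\end{lemma}

\begin{proof}
For the first assertion, apply Lemma~\ref{codimension} to each $Z_y$. For the
second, let $\mathcal L=\OO(-1,0,0)|_{\calU}$, and choose $C_0$ so that
$\pi_*\mathcal L\otimes\OO(C_0,C_0)$ is globally generated. Over the complement
of $\calN$ the morphism $\pi$ is finite, so $\pi^*\pi_*\mathcal L\to\mathcal L$
is surjective there.
\end{proof}

Since $\calU$ is defined over $\Z$, one $C_0$ serves for all $q$.

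\subsection{Points outside a small closed set}
\label{outside}

We need a version of Siu's criterion \cite[Theorem~2.2.15]{lazarsfeld} that
bounds the degree of the exceptional divisor. The proof uses Chardin's
inequality~\cite{chardin}: the Hilbert function of a reduced equidimensional
projective scheme $D$ of dimension $v$ over $k$ is at most
$(\deg D)\binom{i+v}{v}$ in degree $i\ge1$.

\begin{lemma}
\label{siu}
Let $W$ be an integral projective $k$-variety of dimension $w\ge1$, and let
$L_1,L_2$ be very ample classes on $W$. Suppose that
\[
 \delta:=L_1^w>4^w\,w!\;L_1^{w-1}L_2.
\]
Then $2\delta L_1$ has a nonzero section $F$ such that
$L_1\cdot\Gamma\ge2L_2\cdot\Gamma$ for every integral curve $\Gamma\subseteq W$
on which $F$ is not identically zero.
\end{lemma}

\begin{proof}
Embed $W$ by $L_1$. General linear forms $z_0,\dots,z_w$ define a finite
separable morphism $W\to\PP^w$ of degree $\delta$, and for a further general
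linear form $z$, the ratio $z/z_0$ generates the extension of function fields.
The products of $z^i$ with the monomials of degree $2\delta-i$ in
$z_0,\dots,z_w$, for $0\le i<\delta$, are therefore linearly independent on $W$.
So the Hilbert function of $W$ in degree $2\delta$ is at least $\delta^{w+1}/w!$.

Choose general sections $s_1,\dots,s_{4\delta}$ of $L_2$. By the classical
Bertini theorem, each component of the divisor of $\prod s_i$ meets the smooth
locus of $W$ and has multiplicity~$1$. Let $D$ be the reduced union of these
components. It has degree $4\delta L_1^{w-1}L_2$, so its Hilbert function in
degree $2\delta$ is at most
\[
 4\delta\,(L_1^{w-1}L_2)\,(3\delta)^{w-1}<\delta^{w+1}/w!.
\]
Hence some form $F$ of degree $2\delta$ vanishes on $D$ but not on $W$.

On the normalization of $W$, the quotient $F/\prod s_i$ has no polar divisor. It
is thus a regular section of $2\delta(L_1-2L_2)$, and it is nonzero on any curve
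lying above $\Gamma$.
\end{proof}

Fix an integer $R>(1+C_0)\,4^{w_0}\,w_0!$, where $w_0=m+\nu+b$.

\begin{lemma}[The inequality outside a closed set]
\label{mainlemma}
Write $d=aMe+s$ with integers $e,s\ge1$, and let $g\in A_{\le d}^N$ be arbitrary.
There is a closed set $\Sigma\subseteq\Aff^\nu_k$, of codimension at least $mJ$
and degree $d^{O(1)}$, with the following property. Let $K$ be a function field,
and let $x\in U(K)$, $u\in\Aff^\nu(K)-\Sigma(K)$, and $y\in\PP^b(K)$ satisfy
\[
 \Bigl(y,\;g(x)+\sum_\beta u_\beta\,\ell(x)^{e\beta}\Bigr)\in Z(K).
\]
Then
\[
 e\,h(x)\le R\,\bigl(h(y)+h(1:x_1^s:\dots:x_n^s:u)\bigr).
\]
\end{lemma}

\begin{proof}
Write points of $X_k\times\PP^{n+\nu}\times\PP^b$ as
$(x,(v_0:\dots:v_n:u),y)$. Let $H$, $\tau$, $\xi$ be the hyperplane classes of
the three factors, and let $\theta=\tau+\xi$. Let $T$ be the closed subscheme
defined by the equations $v_ix_j^s=v_jx_i^s$. It is a $\PP^\nu$-bundle over
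$X_k\times\PP^b$, so $\dim T\le w_0$. The ratios $v_i/x_i^s$ glue to a section
$\lambda$ of $\tau-sH$ on $T$. Its divisor is
\[
 E=\{v=0\}=X_k\times\PP^{\nu-1}\times\PP^b.
\]

Homogenize the entries of $g$ to degree $d$. The entries of
$\lambda g+\sum u_\beta\ell^{e\beta}$ are then sections of $\tau+aMeH$. Since
$Z$ is bihomogeneous, we may define the closed set
\[
 Y=\Bigl\{(x,(v:u),y)\in T:
 \Bigl(y,\;\lambda g(x)+\sum_\beta u_\beta\ell(x)^{e\beta}\Bigr)\in Z\Bigr\}.
\]
Equations for $Y$ in $T$ are obtained by substituting
$v_ig+x_i^s\sum u_\beta\ell^{e\beta}$, for each $i$, into the equations of $Z$.
Thus $\deg Y=d^{O(1)}$.

On $E$ the term involving $g$ disappears. Hence
$(x,u,y)\mapsto((\ell_0^e:\dots:\ell_m^e),u,y)$ maps $Y\cap E$ to $\calU_k$. It
pulls $\OO(-1,C_0,C_0)$ back to $C_0\theta-aeH$. By Lemma~\ref{model}, this
class, and therefore also $C_0\theta-eH$, has no base point on $Y\cap E$ outside
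$X_k\times\calN_k$. Moreover,
\begin{equation}
\label{smalllocus}
 \dim(X_k\times\calN_k)\le m+b+\nu-M-2=\nu-mJ-2.
\end{equation}

\medskip
\noindent\emph{Claim:} Let $W$ be an irreducible closed subset of $Y$, not
contained in $E$, of dimension $w>\nu-mJ$. Then there is a closed set
$W'\subsetneq W$ of degree $(d\deg W)^{O(1)}$ such that
\begin{equation}
\label{curveinequality}
 eH\cdot\Gamma\le R\,\theta\cdot\Gamma
\end{equation}
for every integral curve $\Gamma\subseteq W$ not contained in $W'$.

\medskip
\noindent\emph{Proof of Claim:} Consider on $W$ the classes
\[
 L_1=eH+R\theta,\qquad L_2=eH+\theta,\qquad
 L_0=L_1-RE=(e+Rs)H+R\xi.
\]
The first two are very ample, and $L_0$ is nef. Both $L_0$ and $H$ are pulled
back from $X_k\times\PP^b$, and $w>\nu-mJ>m+b$. Therefore
\begin{equation}
\label{vanishing}
 H\cdot L_0^{w-1}=0.
\end{equation}

Each component of the effective cycle $E\cdot W$ has dimension
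$w-1\ge\nu-mJ$. By~\eqref{smalllocus}, it is not contained in
$X_k\times\calN_k$, so $C_0\theta-eH$ has a nonzero section on it. Now
\[
 L_1^{w-1}-L_0^{w-1}=R\,E\cdot\sum_{i=0}^{w-2}L_1^iL_0^{w-2-i},
\]
and $L_0$ and $L_1$ are nef. It follows, using~\eqref{vanishing}, that
\[
 (C_0\theta-eH)\cdot L_1^{w-1}\;\ge\;(C_0\theta-eH)\cdot L_0^{w-1}
 \;=\;C_0\,\theta\cdot L_0^{w-1}\;\ge\;0.
\]
Hence
\[
 L_2\cdot L_1^{w-1}\le(1+C_0)\,\theta\cdot L_1^{w-1}\le\frac{1+C_0}{R}\,L_1^w.
\]
By the choice of $R$, Lemma~\ref{siu} applies. Let $W'$ be the zero set of the
section $F$ that it provides. Since $e\le d$, we have $L_1^w\le d^{O(1)}\deg W$,
and this gives the bound on $\deg W'$. Since $L_1-2L_2=(R-2)\theta-eH$, we
obtain~\eqref{curveinequality}. This proves the Claim.

\medskip
\noindent\emph{End of proof of Lemma~\ref{mainlemma}:} Starting with $Y$, repeat
the following operation: discard the irreducible components contained in $E$,
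and replace each remaining component $W$ of dimension greater than $\nu-mJ$ by
$W'$. After at most $w_0$ rounds we reach a closed set $B$ of dimension at most
$\nu-mJ$ and degree $d^{O(1)}$. Every integral curve in $Y$ that is not
contained in $B\cup E$ satisfies~\eqref{curveinequality}.

Let $\Sigma$ be the closure of the image of $B\cap\{v_0\ne0\}$ under the
projection $u/v_0$ to $\Aff^\nu_k$. It has the required dimension and degree.
Given $x,u,y$ as in the statement, the point $(x,(1:x_1^s:\dots:x_n^s:u),y)$
defines a morphism $C\to Y$ whose image is not contained in $B\cup E$. If the
image is a point, then $h(x)=0$. Otherwise \eqref{curveinequality} gives the
result.
\end{proof}

\subsection{Points inside a small closed set}
\label{inside}

Keep the notation $d=aMe+s$. Let $s'=\lfloor(s-r+1)/(r+1)\rfloor$, and assume
$s'\ge1$.

\begin{lemma}
\label{oneequation}
Let $V\subseteq\Aff^n_k$ be an integral locally closed subvariety of positive
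dimension. Let $P$ be a nonzero polynomial of degree at most $\delta$ in $J$
variables over $k(V)$. Then the fraction of $t\in A_{\le s}$ such that
$P(\jet t)=0$ in $k(V)$ is at most $\delta q^{-s'}$.
\end{lemma}

\begin{proof}
We may assume that $x_1$ is nonconstant on $V$. Write $x'=(x_2,\dots,x_n)$.
Choose $t_0\in A_{\le s}$, and polynomials $v_\gamma\in\F_q[x_1]$ of degree at
most $s-r$, uniformly and independently. Then
\[
 t=t_0+\sum_{|\gamma|\le r}(x')^\gamma v_\gamma(x_1)
\]
is uniform in $A_{\le s}$. Fix $t_0$. The products
$\varepsilon_1^i(x'+\varepsilon')^\gamma$ with $i\le r$ and $|\gamma|\le r$ span
$k(V)[\varepsilon]/(\varepsilon)^{r+1}$. So $\jet t$ is the image of the vector
$(D^iv_\gamma)_{i,\gamma}$ under a surjective affine map over $k(V)$. The
condition $P(\jet t)=0$ thus says that $(D^iv_\gamma)$ is a zero of a certain
nonzero polynomial of degree at most $\delta$ over $k(V)$.

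Apply a suitable $\F_q(x_1)$-linear functional $k(V)\to\F_q(x_1)$ to the
coefficients of this polynomial, and rescale. The condition then implies that
$(D^iv_\gamma)$ is a zero of a polynomial $P'$ of degree at most $\delta$ whose
coefficients generate the unit ideal of $\F_q[x_1]$.

Choose an irreducible $\varpi\in\F_q[x_1]$ of degree $s'$. Then $P'$ is nonzero
modulo $\varpi$. The map $v\mapsto(D^iv\bmod\varpi)_{0\le i\le r}$ has kernel
$(\varpi^{r+1})$, and $(r+1)s'\le s-r+1$. So the residues of the $D^iv_\gamma$
are independent and uniform in $\F_{q^{s'}}$. By the Schwartz--Zippel bound,
they form a zero of $P'$ with probability at most $\delta q^{-s'}$.
\end{proof}

Now choose $t_\beta\in A_{\le s}^c$, for $|\beta|=M$, uniformly and
independently. Define a morphism $u\colon U_k\to\Aff^\nu_k$ by
\begin{equation}
\label{defu}
 u_\beta=\ell^{-e\beta}\jet(t_\beta\ell^{e\beta}).
\end{equation}
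List the entries of all the $t_\beta$ as $t_1,\dots,t_{\nu/J}$, and divide the
coordinates of $\Aff^\nu$ accordingly into blocks of size $J$. The Leibniz rule
gives two facts.
\begin{enumerate}
\item[(a)] The $i$th block of $u$ is the product of $\jet t_i$ with a unipotent
matrix over $\OO(U_k)$. The matrix does not depend on any $t_j$.
\item[(b)] The entries of $\Delta^ru$ are polynomials of degree at most
$s+ra(m+1)$.
\end{enumerate}
For (b), note that $\ell^{e\beta}$ divides
$\Delta^rD^\alpha(t_\beta\ell^{e\beta})$ when $|\alpha|\le r$, and that
$D^\alpha$ does not raise degrees.

\begin{lemma}[Avoiding a closed set]
\label{avoid}
Let $\Sigma\subseteq\Aff^\nu_k$ be a closed set of codimension at least $mJ$ and
degree at most $\delta$, where $\delta\ge1$. Then $u^{-1}(\Sigma)$ is infinite
with probability at most $(\delta d)^{O(1)}q^{-s'}$.
\end{lemma}

\begin{proof}
We use induction on $\dim\Sigma$, starting from the empty set. There are at most
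$\nu+1$ steps, so the exponent remains bounded. We may assume that $\Sigma$ is
irreducible.

Let $\Sigma_i$ be the closure of the projection of $\Sigma$ to the first $i$
blocks. Then $0\le\dim\Sigma_i-\dim\Sigma_{i-1}\le J$, and the difference is $J$
when $\Sigma_i=\Sigma_{i-1}\times\Aff^J$. By the hypothesis on the codimension,
there are $m$ indices $i_1<\dots<i_m$ at which
$\Sigma_i\ne\Sigma_{i-1}\times\Aff^J$. For $1\le j\le m$, choose a polynomial
$P_j$ of degree at most $\delta$ that vanishes on $\Sigma_{i_j}$ but not on
$\Sigma_{i_j-1}\times\Aff^J$. Regard $P_j$ as a polynomial in block $i_j$. It
has a coefficient $Q_j$, a polynomial in the earlier blocks, that is not
identically zero on $\Sigma$. The set
\[
 \Sigma'=\Sigma\cap\{Q_1\cdots Q_m=0\}
\]
has smaller dimension than $\Sigma$ and degree at most $m\delta^2$, so the
inductive hypothesis applies to it.

Let $V_0=U_k$ and
\[
 V_j=\{x\in V_{j-1}:Q_j(u(x))\ne0,\ P_j(u(x))=0\}.
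\]
Then $u^{-1}(\Sigma)\subseteq V_m\cup u^{-1}(\Sigma')$. It remains to bound the
probability that $V_m$ is infinite.

Condition on the $t_i$ with $i<i_j$. They determine
$V_{j-1}\cap\{Q_j(u)\ne0\}$, which by (b) has $(\delta d)^{O(1)}$ irreducible
components. Let $V$ be one of positive dimension. By (a) and the nonvanishing of
$Q_j(u)$ on $V$, the function $P_j(u)$ is a nonzero polynomial in $\jet t_{i_j}$
over $k(V)$, of degree at most $\delta$. By Lemma~\ref{oneequation}, it vanishes
on $V$ with probability at most $\delta q^{-s'}$. Thus, outside an event of
probability at most $(\delta d)^{O(1)}q^{-s'}$, we have $\dim V_j\le m-j$ for
all $j\le m$.
\end{proof}

\subsection{Proof of the height inequality}

\begin{proof}[Proof of Theorem~\ref{height}]
The constants $a$, $M$, and $R$ were chosen independently of $q$ and $d$. Put
\[
 \sigma=\frac1{8aMR},\qquad
 e=\Bigl\lfloor\frac{(1-\sigma)d}{aM}\Bigr\rfloor,\qquad s=d-aMe.
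\]
Then $\sigma d\le s<\sigma d+aM$. If $f^0\in A_{\le d}^c$ and the
$t_\beta\in A_{\le s}^c$ are uniform and independent, then the tuple $f$ defined
by~\eqref{perturbation} is uniform in $A_{\le d}^c$.

Fix $f^0$, and let $\Sigma$ be given by Lemma~\ref{mainlemma} for $g=\jet f^0$.
Define $u$ by~\eqref{defu}, so that
$\jet f=g+\sum_\beta u_\beta\ell^{e\beta}$ on $U_k$. By Lemma~\ref{avoid},
$u^{-1}(\Sigma)$ is finite except with probability $d^{O(1)}q^{-s'}$. This is at
most $q^{-\eta d}$, where $\eta=\sigma/(2r+2)$, once $d$ exceeds a bound
independent of $q$.

Suppose that $u^{-1}(\Sigma)$ is finite. Let $x\in U(K)$ and $y\in\PP^b(K)$
satisfy $(y,(\jet f)(x))\in Z(K)$. We may assume that $x$ is nonconstant, so
that $u(x)\notin\Sigma(K)$. By (b),
\[
 h(1:x_1^s:\dots:x_n^s:u(x))\le\bigl(s+ra(m+1)\bigr)h(x).
\]
Lemma~\ref{mainlemma} now gives, for large $d$,
\[
 R\,h(y)\ge\bigl(e-Rs-Rra(m+1)\bigr)h(x)\ge\frac{d}{2aM}\,h(x).
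\]
So $\epsilon=1/(2aMR)$ works on $U$. By Section~\ref{reductions}, this completes
the proof.
\end{proof}

\section{Applications}
\label{applications}

\subsection{From heights to ampleness}
\label{ampleness}

Let $\Sch_d$ be the affine space over $\Z$ that parametrizes $c$-tuples of forms
of degree $d$. Say that a property of geometric points of the $\Sch_d$ holds
\emph{almost everywhere} if there exist $\eta>0$ and, for $d\gg1$, open
subschemes $O_d\subseteq\Sch_d$ such that every geometric point of $O_d$ has the
property and
\[
 \#O_d(\F_q)\ge(1-q^{-\eta d})\,\#\Sch_d(\F_q)\qquad\text{for all }q.
\]

\begin{lemma}
\label{open}
For each $d$, let $G_d$ be a closed subscheme of
$\Sch_d\times\PP^n\times\PP^{b'}$. Write $G_f$ for its fiber over $f$, and $H$
and $\Lambda$ for the two hyperplane classes. Suppose that there are
$\epsilon,\eta,d_0>0$ such that for all $q$ and all $d\ge d_0$, the class
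$\Lambda-\epsilon dH$ is nef on $G_f$ for all but a fraction at most
$q^{-\eta d}$ of the $f\in\Sch_d(\F_q)$. Then almost everywhere, $\Lambda-iH$ is
ample on $G_f$ for all integers $0\le i<\epsilon d$.
\end{lemma}

\begin{proof}
The class $\Lambda-iH$ is a positive combination of $\Lambda-\epsilon dH$ and
the ample class $\Lambda+H$, so it is ample whenever the former is nef.
Ampleness on the fibers of a proper morphism is an open
condition~\cite[9.6.4]{ega}.
\end{proof}

In the next two propositions, $X$ is a closed subscheme of $\PP^n_\Z$ with
fibers of dimension at most $m$. To check nefness we apply Theorem~\ref{height}
in each of the $n+1$ standard affine charts. The generic point of any curve lies
over one of them, and we write out the argument only for $\{x_0\ne0\}$.

\subsection{Cotangent sheaves}
\label{cotangentsection}

\begin{prop}
\label{cotangentZ}
If $c\ge m/2$, there exists $\epsilon>0$ such that almost everywhere,
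$\Omega^1_{X_f}(-i)$ is ample for all integers $0\le i\le\epsilon d$.
\end{prop}

\begin{proof}
Identify $\PP(\Omega^1_{\PP^n})$ with the scheme of pairs consisting of a point
and a line through it. If $\Lambda$ is the Pl\"ucker class of the line, then the
tautological class is $\Lambda-2H$. Let $\calX\to\Sch_d$ be the family of the
$X_f$, and let $G_d=\PP(\Omega^1_{\calX/\Sch_d})$.

A $K$-point of $G_f$ over $\Aff^n$ consists of a point $x$ of $X\cap\Aff^n$ and
a direction $y\in\PP^{n-1}(K)$ such that
\[
 f_i(x)=0,\qquad
 \sum_{j=1}^ny_j\frac{\partial f_i}{\partial x_j}(x)=0\qquad(1\le i\le c).
\]
For each $y$, these are $2c\ge m$ independent linear conditions on the jet of
order $r=1$. The coordinates of $y$ are among the Pl\"ucker coordinates of the
line spanned by $(1,x)$ and $(0,y)$, so $h(y)$ is at most the degree of
$\Lambda$ on $C$. Theorem~\ref{height} therefore gives the hypothesis of
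Lemma~\ref{open}. Finally, $\Omega^1_{X_f}(-i)$ is ample if and only if
$\Lambda-(i+2)H$ is ample on $G_f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cotangent}]
Apply Proposition~\ref{cotangentZ} to the scheme-theoretic image $X'$ of $X$ in
$\PP^n_\Z$. Since $X$ is a closed subscheme of $X'_{\F_q}$, the scheme
$\PP(\Omega^1_{X_f})$ is a closed subscheme of $\PP(\Omega^1_{X'_f})$.
\end{proof}

\begin{rem}
Suppose that $X=\PP^m$, that $2c<m$, and that $f\ne0$. Choose
$v\in\PP^m(k)$ outside $X_f$. The $2c$ forms $f_i$ and $\partial_vf_i$ vanish on
some curve. The lines joining its points to $v$ give a curve in
$\PP(\Omega^1_{X_f})$ on which $\Lambda=H$. So $\Omega^1_{X_f}$ is not ample.
\end{rem}

\begin{cor}
\label{smooth}
Let $X\subseteq\PP^n$ be smooth and projective of dimension $m\ge1$ over $\F_q$,
and let $m/2\le c\le m$. As $d\to\infty$, the fraction of $f\in S_d(\F_q)^c$ such
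that $X_f$ is smooth of dimension $m-c$ with ample cotangent bundle tends to
\[
 \prod_{\operatorname{closed}\,P\in X}
 \Bigl(1-q^{-c\deg P}
 +q^{-c\deg P}\prod_{i=0}^{c-1}\bigl(1-q^{-(m-i)\deg P}\bigr)\Bigr)>0.
\]
The limit remains positive if $X_f$ is also required to contain a given finite
set of closed points.
\end{cor}

\begin{proof}
Without the ampleness condition, this is \cite[Theorem~1.2]{bk}. (For the last
assertion, prescribe that the $f_i$ vanish with independent differentials at the
given points.) By Theorem~\ref{cotangent}, the ampleness condition does not
change the limit.
\end{proof}

\subsection{Subvarieties of hypersurface sections}

\begin{prop}
\label{generaltypeZ}
Let $c=1$. There exists $\epsilon>0$ such that the property in
Theorem~\ref{generaltype} holds almost everywhere, with $W$ taken over the field
of the geometric point $f$.
\end{prop}

\begin{proof}
It suffices to treat varieties $W$ of one dimension $w$, where
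$1\le w\le\min(m,n)$. Let $r=m$ and $\rho=\binom{w+r}{r}>m$. Let $\Gr$ be the
Grassmannian of rank $\rho$ quotients of $S_r(\Z)$, with Pl\"ucker class
$\Lambda$.

For a point $x$ with $x_i\ne0$, let $T_{i,x}f$ be the unique form of degree $r$
such that $(T_{i,x}f)/x_i^r\equiv f/x_i^d\pmod{\mm_x^{r+1}}$ on $\PP^n$. Let
$G_d$ be the set of $(f,x,\gamma)\in\Sch_d\times X\times\Gr$ such that for each
$i$, either $x_i=0$ or $\gamma(T_{i,x}f)=0$. For each $i$ this condition is
closed, so $G_d$ is closed.

Let $(x,\gamma)$ be a $K$-point of $G_f$ over $\Aff^n$. By Taylor's formula,
$T_{0,x}f=\Theta_x((\jet f)(x))$, where $\Theta_x\colon K^J\to S_r(K)$ is an
isomorphism whose matrix entries are polynomials in $x$ of degree at most $r$.
Hence $y:=\gamma\circ\Theta_x$ is a rank $\rho$ quotient of $K^J$ that kills
$(\jet f)(x)$. In Pl\"ucker coordinates,
\[
 h(y)\le h(\gamma)+r\rho\,h(x).
\]
Apply Theorem~\ref{height} with $Z=\{(y,z):y(z)=0\}$, where $y$ runs over the
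Grassmannian; the nonempty fibers of $Z$ have codimension $\rho$. This gives the
hypothesis of Lemma~\ref{open}. So for some $\epsilon'>0$, almost everywhere,
$\Lambda-iH$ is ample on $G_f$ for $0\le i<\epsilon'd$.

Fix such an $f$, and let $\phi\colon W\to X_f$ be generically unramified. Let
$\calP$ be the sheaf of principal parts of order $r$ of $\phi^*\OO(r)$. It has a
filtration with quotients $\Sym^i\Omega^1_W\otimes\phi^*\OO(r)$ for
$0\le i\le r$. So it is locally free of rank $\rho$, and
\[
 \det\calP\simeq\omega_W^{\otimes\mu}\otimes\phi^*\OO(r\rho),
 \qquad\mu=\binom{w+r}{w+1}\ge1.
\]
The natural map $S_r(\Z)\otimes\OO_W\to\calP$ is surjective wherever $\phi$ is
unramified. It thus defines a rational map $\gamma$ from $W$ to $\Gr$. This is a
morphism on an open set $W^\circ$ whose complement has codimension at least $2$,
and on $W^\circ$ the maximal minors give an injection
$\gamma^*\Lambda\hookrightarrow\det\calP$.

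Since $f\circ\phi=0$, the morphism $(\phi,\gamma)$ sends the unramified locus of
$\phi$ into $G_f$. It therefore sends all of $W^\circ$ into $G_f$. Let
$\epsilon=\epsilon'/(2\mu)$ and $i=r\rho+\mu\lceil\epsilon d\rceil$. For
$d\gg1$ we have $i<\epsilon'd$, so some positive multiple of $\Lambda-iH$ has a
section on $G_f$ whose pullback to $W^\circ$ is nonzero. This gives a nonzero
section of a positive power of
$\omega_W\otimes\phi^*\OO(-\lceil\epsilon d\rceil)$ on $W^\circ$, and the section
extends to $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{generaltype}]
Apply Proposition~\ref{generaltypeZ} to the scheme-theoretic image of $X$ in
$\PP^n_\Z$.
\end{proof}

\subsection{Singular loci}

The following implies Conjecture~5.2 of~\cite{poonen}, which asks for a bound
$O(p^{-2})$.

\begin{cor}
\label{singular}
Let $X$ be a quasiprojective subscheme of $\PP^n_\Z$ that is smooth of relative
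dimension $m$ over $\Z$. There exists $\eta>0$ such that for $d\gg1$ and all
primes $p$, the fraction of $f\in S_d(\F_p)$ such that $X_f$ fails to be smooth
of dimension $m-1$ along some curve is at most $p^{-\eta d}$.
\end{cor}

\begin{proof}
The closure of $X$ is flat over $\Z$, so its fibers have dimension at most $m$.
On $X\cap\Aff^n$, the relative tangent space defines a morphism $x\mapsto y(x)$
to the Grassmannian of $m$-dimensional subspaces of $\Aff^n$. It is given by
polynomials on each member of a finite open cover, so $h(y(x))\le C_1h(x)$ with
$C_1$ independent of $p$.

At a singular point $x$ of $X_f$, the function $f$ vanishes and $df$ vanishes on
$y(x)$. These are $m+1$ independent linear conditions on the jet of order $1$.
If $f$ is not exceptional for Theorem~\ref{height}, then a curve of such points
gives $\epsilon d\le C_1$, which is false for large $d$.
\end{proof}

\section{An open question}
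\label{openquestion}

The constant $\epsilon$ produced by our proof is very small. In contrast, a
curve of degree $\delta$ and geometric genus $g$ on a very general complex
hypersurface of degree $d$ in $\PP^n$ satisfies
$2g-2\ge(d-O_n(1))\,\delta$, by~\cite{clemens}.

\begin{question}
For $X=\PP^n$, does the property in Theorem~\ref{generaltype} hold with
probability tending to $1$ for every $\epsilon<1$?
\end{question}

We have also treated only tuples of forms of equal degree, whereas the theorem
of~\cite{xie} over infinite fields allows arbitrary large degrees.

\section{An arithmetic analogue}
\label{arithmetic}

Over $\Z$, the requirement that every fiber of a hypersurface section be smooth
is met only with density zero~\cite[Section~5]{poonen}. The positivity
conditions behave in the opposite way. Define the upper and lower densities of a
subset of $S_d(\Z)^c$ by counting tuples with coefficients in $[-B,B]$ and
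letting $B\to\infty$.

\begin{theorem}[Positivity in every fiber]
\label{everyfiber}
Let $X$ be a closed subscheme of $\PP^n_\Z$ with fibers of dimension at most
$m$. There exists $\eta>0$ such that for $d\gg1$, each of the following sets has
lower density at least $1-\sum_pp^{-\eta d}$:
\begin{enumerate}
\item[(a)] for a fixed $c\ge m/2$, the set of $f\in S_d(\Z)^c$ such that every
fiber of $X_f\to\Spec\Z$ has ample cotangent sheaf;
\item[(b)] the set of $f\in S_d(\Z)$ such that every positive-dimensional
subvariety of every geometric fiber of $X_f\to\Spec\Z$ is of general type.
\end{enumerate}
In particular, these lower densities tend to $1$ as $d\to\infty$.
\end{theorem}

We use Ekedahl's sieve~\cite{ekedahl}; see also \cite[Lemma~21]{ps}. It states
that if $V$ is a closed subscheme of an affine space over $\Z$ and $V_\Q$ has
codimension at least $2$, then the upper density of the set of integer points
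whose reduction lies in $V(\F_p)$ for some prime $p>P$ tends to $0$ as
$P\to\infty$.

\begin{proof}[Proof of Theorem~\ref{everyfiber}]
Let $O_d$ be the open subscheme provided by Proposition~\ref{cotangentZ} in case
(a), or by Proposition~\ref{generaltypeZ} in case (b). Let $V$ be its
complement in $\Sch_d$. For every $q$, the set $V(\F_q)$ is a fraction at most
$q^{-\eta d}$ of $\Sch_d(\F_q)$. By the Lang--Weil estimates~\cite{lw},
$V_{\F_p}$ has codimension at least $\eta d$ for every $p$. Hence the same is
true of $V_\Q$.

Assume that $\eta d\ge2$. The $f$ whose reduction lies in $V(\F_p)$ for some
$p\le P$ have density at most $\sum_pp^{-\eta d}$. Ekedahl's sieve handles the
primes $p>P$. Letting $P\to\infty$, we find that the $f$ whose reductions all
lie in $O_d$ have lower density at least $1-\sum_pp^{-\eta d}$. For such an $f$,
the generic point of $\Spec\Z$ also maps into $O_d$, because $O_d$ is open.
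\end{proof}

\begin{rem}
The proof gives more in characteristic $0$. For $X$ over $\Q$ and $c\ge m/2$, the
tuples of degree $d$ for which $\Omega^1_{X_f}$ is not ample lie in a closed set
of codimension at least $\eta d$. For $X=\PP^m$ this strengthens the equal
degree case of Debarre's conjecture, which asks only for positive codimension.
Moreover, $f$ lies in $O_d(\Q)$ as soon as its reduction modulo $2$ lies in
$O_d(\F_2)$. So $\Omega^1_{X_f}$ is ample over $\Q$ for all but a fraction at
most $2^{-\eta d}$ of the tuples with coefficients in $\{0,1\}$.
\end{rem}

\end{document}
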